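\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\rr}{\mathbb R}
\newcommand{\calm}{\mathcal M}
\newcommand{\cals}{\mathcal S}
\newcommand{\calu}{\mathcal U}
\newcommand{\calv}{\mathcal V}
\newcommand{\one}{\mathbf 1}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}
\title{Maximal operators for Riesz products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider averages over dilates of the Riesz product $\prod_{i\geq0}(1+a\cos2\pi b^iy)$, a singular measure on $\rr$ whose Fourier transform does not tend to zero. For every integer $b\geq4$ and all sufficiently small $a$, we prove that the maximal operator over dilations $1\leq r\leq2$ is of weak type $(2,2)$ and bounded on $L^p(\rr)$ for $p>2$, with no loss of derivatives. The estimate is arithmetic in nature: it fails if the measure is translated by a generic amount. The proof combines a cluster expansion for the correlation of two affine copies of the measure with hypercontractivity and an induction on the number of dilations.
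\end{abstract}

\section{Introduction}
\subsection{Maximal operators}

Fix an integer $b\geq4$. For $0<a\leq1$ and $n\geq0$, let
\[
R^a_n(y)=\prod_{0\leq i<n}(1+a\cos2\pi b^iy).
\]
These functions are probability densities on $[1,2]$, and they converge weakly to the \emph{Riesz product} $\mu$. This measure is singular and has no atoms \cite[V.7]{zygmund}, and it is carried by a set of Hausdorff dimension less than 1 \cite{peyriere}. Modulo 1 it is invariant under multiplication by $b$, and
\begin{equation}\label{nodecay}
\widehat\mu(b^j)=a/2\quad\text{for all }j\geq0.
\end{equation}
Our subject is the pair of restricted maximal operators introduced by {\L}aba and Pramanik \cite{LP}, which here take the form
\begin{align*}
\calm f(x)&=\sup_{1\leq r\leq2,\ n\geq0}\int_1^2|f(x+ry)|R^a_n(y)\,dy,\\
\mathfrak Mf(x)&=\sup_{1\leq r\leq2}\int|f(x+ry)|\,d\mu(y).
\end{align*}
All functions are assumed to be Borel.

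\subsection{The main results}

\begin{theorem}\label{main}
There is an absolute constant $a_0>0$ such that, for all $b\geq4$ and $0<a\leq a_0$, the operators $\calm$ and $\mathfrak M$ are of weak type $(2,2)$ and bounded on $L^p(\rr)$ for $p>2$.
\end{theorem}

As far as we know, this is the first $L^p$ bound for such an operator in one dimension in which the measure has no Fourier decay at all. It has the following consequences.

\begin{theorem}\label{cons}
Let $\mu$ be as in Theorem \ref{main}.
\begin{enumerate}[(a)]
\item If $E$ is a Borel set with $|E|=0$, then for a.e.\ $x$ we have $\mu\{y:x+ry\in E\}=0$ simultaneously for all $r>0$.
\item Let $2<p<\infty$, and suppose that $f\in L^p(\rr)$ obeys the Dini condition $\sum_{m\geq0}\sup_{|h|\leq2^{-m}}\|f(\cdot+h)-f\|_p^p<\infty$. Then
\[
\lim_{r\to0}\int f(x+ry)\,d\mu(y)=f(x)\quad\text{for a.e. }x.
\]
\end{enumerate}
\end{theorem}

The position of $\mu$ relative to the centre of dilation is essential.

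\begin{proposition}\label{shift}
Let $0<a\leq1$, and suppose that $\{b^tc:t\geq0\}$ is dense modulo 1, as it is for a.e.\ $c$. Then the operator $\mathfrak M$ associated with the translate of $\mu$ by $c$ is unbounded on $L^p(\rr)$ for every $p<\infty$.
\end{proposition}

\noindent\textit{Remarks.}
\begin{enumerate}[1.]
\item By Proposition \ref{shift}, Theorem \ref{main} cannot be deduced from any translation invariant property of $\mu$. This rules out arguments based only on ball conditions, on the size of $|\widehat\mu|$, or on decoupling constants.
\item We do not settle the corresponding question for the middle-third Cantor measure. Our proof needs $a$ to be small, and it uses the fact that $\mu$ is a convolution of two Riesz products on the circle.
\item We also do not bound the supremum over all $r>0$, which would remove the Dini condition from Theorem \ref{cons}(b). The passage to all scales in \cite[Section 7]{LP} uses decay in the frequency, and there is none here. We do not know the optimal range of $p$ or $a$.
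\end{enumerate}

\subsection{Motivation}
\subsubsection{Maximal estimates and Fourier decay}

The spherical maximal theorem, and its extension by Rubio de Francia \cite{rdf}, rest on the fact that averaging makes high frequencies small. {\L}aba and Pramanik \cite{LP} discovered that maximal estimates also hold for certain random Cantor measures on the line, of any dimension greater than $2/3$, and thereby answered a question of Aversa and Preiss. Shmerkin and Suomala \cite{SS} improved the exponents and reached every dimension greater than $1/2$. Both proofs split the operator into pieces, one for each scale, whose norms decay exponentially.

For $\mu$, the pieces do not decay. By (\ref{nodecay}), the average with $r=1$ multiplies each function $e^{2\pi ib^jx}$ by the same constant. The same difficulty occurs for every singular measure that is invariant under multiplication by an integer.

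\subsubsection{Measures with arithmetic structure}

Aversa and Preiss asked what happens for the middle-third Cantor measure; see \cite{laba} for the history. {\L}aba \cite{laba} used decoupling to treat a class of Cantor measures that includes self-similar ones without Fourier decay. She obtained bounds from a Sobolev space $L^p_\delta$ to $L^p$, and left open whether the loss of derivatives can be removed. Brokering Pinilla, Iosevich and Krause \cite{BIK} recently proved $L^2$ estimates without loss for Cantor measures in base $b$, when $r$ is confined to the powers of $b$.

The geometric form of the problem asks whether a null set can contain a scaled copy of a given Cantor set around every point. M\'ath\'e showed that for some Cantor sets it can; see Keleti's survey \cite{keleti}. Lower bounds on the dimension of such unions follow from work of Hochman \cite{hochman} and from the projection theorems of Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ}. These results do not yield positive measure. Theorems \ref{main} and \ref{cons}(a) give estimates without loss, over a full interval of dilations, for a classical measure of this arithmetic type.

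\subsection{Outline of the proofs}

Let $B(\ell)$ be the largest norm of a maximal operator formed with $e^\ell$ dilations. We prove that $B(\ell)$ exceeds $B(\ell/2)$ only by a summable error.

As in \cite{bourgain,LP}, we linearize, dualize, and study correlations of pairs of affine copies of the measure. Dilations $r$ and $r'$ interact at a frequency $\xi$ when $r\xi$ and $r'\xi$ are both close to sums of signed powers of $b$. Such an interaction may be a superposition of several independent ones. Cumulants isolate the connected interactions, and in Section \ref{sec-corr} we show that the total size of those involving $m$ digits grows at most exponentially in $m$. Interactions with more than $\log\ell$ digits can then be absorbed.

The remaining interactions take place inside \emph{stars}, which are families of dilations that turn one common frequency into an integer with few digits. Section \ref{sec-stars} shows that, up to small errors, the averages of a given function over a star take only a few different forms. This is the only place where the position of $\mu$ matters. In Section \ref{sec-est} we prove that stars which are rarely selected contribute little. There are few other stars, so we are left with a much smaller family of dilations.

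Several tools are borrowed. The cluster expansion is that of Koteck\'y and Preiss \cite{KP}. Lemma \ref{level} is a form of the level inequalities of Boolean analysis \cite[Section 9.5]{odonnell}. The dyadic splitting in Section \ref{sec-stars} is the Rademacher--Menshov device, and the selection of stars by mass is in the spirit of Fefferman \cite{fefferman}. The example in Proposition \ref{shift} follows the pattern of Bourgain's entropy method \cite{bourgain-entropy}.

\section{General properties of Riesz products}

We write $e(t)=e^{2\pi it}$ and $\jb z=1+|z|$. Constants $C$ may depend on $b$ unless they are called absolute. We put
\[
s=\sqrt{2a}
\]
and assume that $s\leq s_0$, where $s_0\leq1/4$ is a sufficiently small absolute constant. The letter $\rho$ denotes any amplitude in $(0,s_0]$; we will use $\rho=a$ and $\rho=s$.

\subsection{Words}

A \emph{word} is an integer $\eta=\sum_{i\geq0}\epsilon_ib^i$ with $\epsilon_i\in\{-1,0,1\}$. This representation is unique. Let $\supp\eta=\{i:\epsilon_i\neq0\}$, and define the \emph{weight} of $\eta$ to be $w(\eta)=\#\supp\eta$. Let $\Lambda_j$ be the set of words with leading term $+b^j$. Then
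\begin{equation}\label{size}
\tfrac23b^j<\eta<\tfrac43b^j\ \text{ if }\eta\in\Lambda_j,\qquad
|\eta|<\tfrac13b^j\ \text{ if }\supp\eta\subset[0,j),
\end{equation}
and
\[
R_n^\rho(y)=\sum_{\supp\eta\subset[0,n)}(\rho/2)^{w(\eta)}e(\eta y).
\]
The logarithm of the $i$-th factor of $R_n^\rho$ changes by $O(\rho\min(1,b^i|t|))$ under translation by $t$. Also $\sum_{i<n}\min(1,b^i|t|)=O(\log(1+b^n|t|))$. Both implied constants are absolute, so for small $s_0$ we have
\begin{equation}\label{harnack}
|R_n^\rho(y+t)-R_n^\rho(y)|\leq b^n|t|\,R_n^\rho(y).
\end{equation}

For $\supp\eta\subset[0,n)$, define
\[
\nu^\rho_{\eta,n}(y)=e(\eta y)\prod_{0\leq i<n,\ i\notin\supp\eta}(1+\rho\cos2\pi b^iy).
\]
Let $\eta\in\Lambda_j$ and $j<J$. Comparing Fourier coefficients and using $(s/2)^2=a/2$, we obtain the following identities for convolution on $\rr/\mathbb Z$:
\begin{equation}\label{factor}
\begin{gathered}
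R_J^a=R_J^s*R_J^s,\\
\nu^a_{\eta,j+1}=\nu^s_{\eta,j+1}*\nu^s_{\eta,J}
=(2/s)^{w(\eta)-1}\,\nu^s_{\eta,j+1}*\nu^s_{b^j,J}.
\end{gathered}
\end{equation}
Since every factor is at least $1/2$, we also have
\begin{equation}\label{dominate}
|\nu^s_{\eta,j+1}|\leq2^{w(\eta)}R_j^s.
\end{equation}

\subsection{Two hypercontractive estimates}

Let $t_0,t_1,\dots$ be independent and uniformly distributed on the unit circle, and write $t^\eta=\prod t_i^{\epsilon_i}$. Hypercontractivity of the Poisson semigroup \cite{bonami,weissler} gives
\begin{equation}\label{hyper}
\Big\|\sum_{w(\eta)\leq m}c_\eta t^\eta\Big\|_q\leq q^{m/2}\Big(\sum|c_\eta|^2\Big)^{1/2},\qquad q\geq2.
\end{equation}

\begin{lemma}\label{L4}
Let $1\leq r\leq3$ and $u\in L^2(\rr)$. Suppose that $\widehat u(\xi)=0$ unless $r\xi$ lies within $1/2$ of a word of weight $m$. Then $\|u\|_{L^4[0,1]}\leq4^m\|u\|_2$.
\end{lemma}

\begin{proof}
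Let $P(y)=\sum_{w(\eta)=m}c_\eta e(\eta y)$ be a finite sum. It equals $2^m$ times the convolution of $\sum c_\eta t^\eta e(\eta y)$ with the probability density $\prod_{i<n}(1+\mathrm{Re}[\bar t_ie(b^iy)])$, for $n$ large. Averaging in $t$ and using (\ref{hyper}) gives $\|P\|_{L^4[0,1]}\leq4^m(\sum|c_\eta|^2)^{1/2}$. Now write
\[
u(x)=\frac1r\int_{-1/2}^{1/2}e(\vartheta x/r)\sum_{w(\eta)=m}\widehat u\Big(\frac{\eta+\vartheta}r\Big)e(\eta x/r)\,d\vartheta
\]
and apply the Minkowski and Cauchy--Schwarz inequalities.
\end{proof}

\begin{lemma}\label{level}
Let $E\subset[0,1]$ and $1\leq r\leq2$. For $\supp\eta\subset[0,J)$, put
\[
d_\eta(z)=\int_E\nu^s_{\eta,J}\Big(\frac{z-x}r\Big)dx,\qquad
p(z)=\int_ER_J^s\Big(\frac{z-x}r\Big)dx.
\]
Then for all $m,\ell\geq1$ and all $z$,
\[
\sum_{w(\eta)\leq m}|d_\eta(z)|^2\leq(C\ell)^m\big(p(z)+e^{-2\ell}\big)^2.
\]
\end{lemma}

\begin{proof}
Fix $z$, and let
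\[
G(t)=\int_E\prod_{i<J}\Big(1+\mathrm{Re}\Big[\Big(s+\frac{t_i}2\Big)e\Big(b^i\frac{z-x}r\Big)\Big]\Big)dx
=\sum_\eta4^{-w(\eta)}d_\eta(z)t^\eta.
\]
The integrand is nonnegative and has mean 1 over its period $r$, so $0\leq G\leq2$. The mean of $G$ is $p=p(z)$. Take $q=2\ell$. By the dual of (\ref{hyper}), the part of $G$ of weight at most $m$ has $L^2$ norm at most
\[
q^{m/2}\|G\|_{q'}\leq2q^{m/2}p^{1-1/q}\leq2e\,q^{m/2}(p+e^{-q}).\qedhere
\]
\end{proof}

\section{Preliminary reductions}
\subsection{Finite families of dilations}

With $\mathrm{sinc}\,t=\sin(\pi t)/(\pi t)$, let
\[
\chi(z)=\mathrm{sinc}^2\Big(\frac z{10}\Big)+\mathrm{sinc}^2\Big(\frac z{10}+\frac12\Big),\qquad\omega(z)=c_0\chi(z/2)^4,
\]
where $c_0$ is chosen so that $\int\omega=1$. Then $\chi\asymp\jb z^{-2}$, and $\widehat\chi$ is Lipschitz and supported in $[-\frac1{10},\frac1{10}]$. Likewise $\omega\asymp\jb z^{-8}$, and $\widehat\omega$ is supported in $[-\frac15,\frac15]$. We use the dual norms
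\[
\|H\|_\omega^2=\int|H|^2\omega,\qquad\|F\|_*^2=\int|F|^2\omega^{-1}.
\]
For a pair $\sigma=(r,n)$, define
\[
T^\rho_\sigma F(x)=\int_\rr F(z)R_n^\rho\Big(\frac{z-x}r\Big)dz,\qquad x\in[0,1],
\]
and abbreviate $T_\sigma=T_\sigma^a$. Let $B(\ell)$ be the least constant such that
\[
\int_0^1\max_{\sigma\in\calv}T_\sigma F\leq B(\ell)\|F\|_*
\]
for all $F\geq0$ and all families $\calv$ of at most $e^\ell$ pairs with $1\leq r\leq\frac{11}{10}$. By duality, for such families and disjoint sets $E_\sigma\subset[0,1]$,
\begin{equation}\label{dual}
\Big\|\sum_{\sigma\in\calv}T_\sigma^*\one_{E_\sigma}\Big\|_\omega\leq B(\ell).
\end{equation}
Since $T_\sigma^*\one_{[0,1]}\leq2$, we have $B(\ell)\leq2e^\ell<\infty$. Sections \ref{sec-stars}--\ref{sec-est} are devoted to the following estimate.

\begin{proposition}\label{recursion}
For all sufficiently large $\ell$,
\[
B(\ell)\leq B(\ell/2)+\ell^{-1}(B(\ell)+1).
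\]
\end{proposition}

\subsection{Deduction of Theorem \ref{main}}

The proposition says that $B(\ell)+1\leq(1-\ell^{-1})^{-1}(B(\ell/2)+1)$. Iterating, we see that $\sup_\ell B(\ell)<\infty$.

Let $\calm_0$ be $\calm$ with $r$ restricted to $[1,\frac{11}{10}]$. For fixed $n$ the averages are continuous in $r$, so monotone convergence gives
\begin{equation}\label{local}
\int_0^1\calm_0g\leq C\|g\|_2\quad\text{whenever }\supp g\subset[0,5].
\end{equation}
We upgrade this by Stein's method of random translations \cite{stein}. Let $f$ be supported in $[0,1]$, and suppose that $K=\{\calm_0f>\lambda\}\subset[-3,0]$ has positive measure. Choose $N=\lceil4/|K|\rceil$ independent uniform points $h_i\in[0,4]$. The expected measure of $[0,1]\cap\bigcup(K+h_i)$ is at least $1-e^{-1}$, so for some choice this measure exceeds $1/2$. Applying (\ref{local}) to $g=\max_i|f(\cdot-h_i)|$ gives $\lambda\leq CN^{1/2}\|f\|_2$. Hence $|K|\leq C\lambda^{-2}\|f\|_2^2$.

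A general $f$ is a sum of pieces supported in unit intervals, and the maximal functions of the pieces have boundedly overlapping supports. Thus $\calm_0$ is of weak type $(2,2)$. So is $\calm$, by rescaling finitely many times.

For nonnegative lower semicontinuous $f$, weak convergence gives $\mathfrak Mf\leq\calm f$. Every Borel function $|f|\in L^2$ has a lower semicontinuous majorant whose norm is arbitrarily close to $\|f\|_2$, so $\mathfrak M$ is also of weak type $(2,2)$. Interpolation with $L^\infty$ completes the proof.\qed

\section{Dilations with few digits}\label{sec-stars}

From now on $\ell$ is large, and
\[
W=\lceil\log\ell\rceil,\qquad L=\exp((\log\ell)^5).
\]
A \emph{star} is a set $\cals$ of at most $e^\ell$ pairs $(r,n)$, with $1\leq r\leq3$, for which there are $j\geq0$ and a real number $k>0$ such that
\[
kr\in\Lambda_j\quad\text{and}\quad w(kr)\leq W\quad\text{for all }(r,n)\in\cals.
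\]

\begin{proposition}\label{star}
Let $\cals$ be a star, and let $\|\jb z^2F\|_2\leq1$.
\begin{enumerate}[(a)]
\item We have $\big\|\max_{\sigma\in\cals}|T^\rho_\sigma F|\big\|_{L^4[0,1]}\leq L$.
\item There is an equivalence relation on $\cals$, depending on $F$ and with at most $\exp((\log\ell)^8)$ classes, such that
\[
\Big\|\max_{\sigma\sim\tau}|T^\rho_\sigma F-T^\rho_\tau F|\Big\|_{L^4[0,1]}\leq L^{-8}.
\]
\end{enumerate}
\end{proposition}

Splitting $\cals$ into at most $2^W$ parts, we may assume that the words $\eta=kr$ all have the same weight $w$ and the same sequence of signs. The factor $2^W$ will be absorbed by the estimates below. Thus
\[
\eta=\sum_{u=1}^w\epsilon_ub^{i_u},\qquad j=i_1>\dots>i_w\geq0.
\]
Put $i_0=0$ and $i_{w+1}=n$. We call the differences $i_u-i_v$, $0\leq u,v\leq w+1$, the \emph{coordinates} of $(r,n)$. There are $P\leq(W+2)^2$ of them. Let $S=\lceil20\ell\rceil$.

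\subsection{The cells associated with a frequency}

\begin{lemma}\label{cells}
For each $\xi\in\rr$, the range of every coordinate can be cut into at most $\ell^{CW}$ intervals, measurably in $\xi$, so that the products of these intervals, called \emph{$\xi$-cells}, have the following property.

Let $(r,n),(\tilde r,\tilde n)\in\cals$ lie in the same $\xi$-cell, and let $\zeta$ be a word with $w(\zeta)\leq S$ and $|\zeta/r-\xi|\leq\frac1{10}$. Then there is a word $\tilde\zeta$ of the same weight such that
\[
|\tilde\zeta/\tilde r-\zeta/r|\leq e^{-10\ell},\qquad
\supp\tilde\zeta\subset[0,\tilde n)\iff\supp\zeta\subset[0,n).
\]
\end{lemma}

\begin{proof}
We first note that if $X\neq0$ is a sum of $N$ terms $\pm b^e$, then one of them satisfies
\begin{equation}\label{powers}
|X|/N\leq b^e\leq2|X|.
\end{equation}
Otherwise the terms of modulus less than $|X|/N$ would contribute less than $|X|$. The remaining terms would then have a nonzero sum of modulus less than $2|X|$. This is impossible, since that sum is an integer multiple of a power of $b$ exceeding $2|X|$.

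If no member of $\cals$ admits a word $\zeta$ as in the statement, we use a single cell. Otherwise let $(r^0,\zeta^0)$ be the first such choice in a fixed enumeration. Write $i_u^0$ for the exponents of $\eta^0=kr^0$, and $e_v^0$ for those of $\zeta^0$. For any $(r,\zeta)$ as in the statement, put $\Sigma=\zeta\eta^0-\eta\zeta^0$. Then
\begin{equation}\label{Sigma}
\frac\zeta r-\frac{\zeta^0}{r^0}=\frac\Sigma{r\eta^0},\qquad\text{so that}\quad|\Sigma|\leq\tfrac35\eta^0<b^j.
\end{equation}

Let $e_1>e_2>\cdots$ be the exponents of $\zeta$, and let $\zeta_t$ be the sum of its first $t$ terms. For $0\leq t<w(\zeta)$, the number
\[
\zeta_t\eta^0-\eta\zeta^0=\Sigma-(\zeta-\zeta_t)\eta^0
\]
has modulus comparable to $b^{e_{t+1}+j}$, by (\ref{size}) and (\ref{Sigma}). The left side is a sum of at most $2WS$ signed powers of $b$. By (\ref{powers}), $e_{t+1}+j$ is within $C\log\ell$ of some $i_u+e_v^0$, or of some $e_{t'}+i_u^0$ with $t'\leq t$. It follows by induction that
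\[
e_t=i_{u(t)}+\gamma_t,\qquad\gamma_t\in\Gamma,
\]
where $\Gamma$ consists of the integers
\[
e_v^0-j+\sum_{u=1}^wm_u(i_u^0-j)+h,\qquad0\leq m_u\leq S,\quad|h|\leq CS\log\ell.
\]
Let $\Gamma'$ consist of $0$, the $e_v^0$, and the elements of $\Gamma$ and of all the sets $\Gamma+i_u^0$. This set depends only on $\xi$, and $\#\Gamma'\leq\ell^{CW}$.

Declare two pairs to be in the same cell if, for all $u,v$ and all $\gamma,\gamma'\in\Gamma'$, their values of
\[
(i_u+\gamma)-(i_v+\gamma')
\]
are equal, or are both greater than $S$, or are both less than $-S$. This cuts the range of each coordinate into at most $\ell^{CW}$ intervals.

Given $(\tilde r,\tilde n)$ in the cell of $(r,n)$, set $\tilde e_t=\tilde i_{u(t)}+\gamma_t$. These integers are strictly decreasing and nonnegative, and $\tilde e_1<\tilde n$ if and only if $e_1<n$. Let $\tilde\zeta$ have these exponents and the signs of $\zeta$, and let $\tilde\Sigma=\tilde\zeta\eta^0-\tilde\eta\zeta^0$.

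Arrange the exponents occurring in $\Sigma$, together with $j$, into maximal runs with consecutive gaps at most $S$. Do the same for $\tilde\Sigma$. All these exponents have the form $i_u+\gamma$ with $\gamma\in\Gamma'$. Hence the runs correspond to one another, in the same order, and corresponding runs are translates of each other.

Every run lying above the one containing $j$ contributes zero to $\Sigma$. Indeed, the highest run with a nonzero contribution would otherwise force $|\Sigma|\geq\frac12b^{j+S}$, contrary to (\ref{Sigma}). These runs therefore contribute zero to $\tilde\Sigma$ as well. The run containing $j$ is identical in the two sums, and the lower runs contribute at most $2WSb^{j-S}$ to each. Thus
\[
|\tilde\Sigma-\Sigma|\leq4WSb^{j-S}.
\]
Similarly $|\tilde\eta-\eta|\leq2Wb^{j-S}$, so that $|\tilde r-r|\leq CWb^{-S}$. The identity in (\ref{Sigma}) now gives $|\tilde\zeta/\tilde r-\zeta/r|\leq CWSb^{-S}\leq e^{-10\ell}$.
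\end{proof}

\subsection{Proof of Proposition \ref{star}}

Write $Q_\sigma f=T_\sigma^\rho(\chi f)$. For $\sigma=(r,n)$, Fourier expansion gives
\[
Q_\sigma f(x)=\sum_{\nu\geq0}\frac{(2\pi ix)^\nu}{\nu!}\int\widehat f(\xi)e(\xi x)
\sum_{\supp\zeta\subset[0,n)}(\rho/2)^{w(\zeta)}\psi_\nu\Big(\frac\zeta r-\xi\Big)d\xi,
\]
where $\psi_\nu(\theta)=\theta^\nu\widehat\chi(\theta)$. The functions $\psi_\nu$ are uniformly bounded and uniformly Lipschitz. For each $\xi$, at most one $\zeta$ contributes.

All $L^4$ norms in this proof are over $[0,1]$. By Lemma \ref{L4}, the words of weight $m$ contribute at most $C(2\rho)^m\|f\|_2\leq C2^{-m}\|f\|_2$ to $\|Q_\sigma f\|_4$. In particular,
\begin{equation}\label{Q1}
\|Q_\sigma f\|_4\leq C\|f\|_2.
\end{equation}
Suppose that $\sigma$ and $\tau$ lie in the same $\xi$-cell for a.e.\ $\xi$ at which $\widehat f\neq0$. By Lemma \ref{cells}, applied in both directions, their multipliers of weight $m\leq S$ differ there by at most $C(\rho/2)^me^{-10\ell}$. The higher weights contribute $O(2^{-S})$. Hence, again by Lemma \ref{L4},
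\begin{equation}\label{Q2}
\|Q_\sigma f-Q_\tau f\|_4\leq Ce^{-10\ell}\|f\|_2.
\end{equation}

For each coordinate, list in increasing order the values that it takes on $\cals$. There are at most $e^\ell$ of them. A \emph{box} is a product of dyadic intervals in these $P$ lists that contains a member of $\cals$. Each value belongs to $O(\ell)$ dyadic intervals, and each interval of values is a disjoint union of $O(\ell)$ of them. Thus, with $L_0=\exp(C(\log\ell)^4)$:
\begin{enumerate}[(i)]
\item each $\sigma\in\cals$ lies in at most $L_0$ boxes;
\item for each $\xi$, we can partition $\cals$ into at most $L_0$ boxes, each contained in a $\xi$-cell.
\end{enumerate}

Now let $F=\chi f$, so that $\|f\|_2\leq C$. Let $f_\Box$ be the Fourier projection of $f$ to the set of $\xi$ whose partition uses the box $\Box$. Then
\[
\sum_\Box\|f_\Box\|_2^2\leq CL_0,\qquad f=\sum_{\Box\ni\sigma}f_\Box\quad\text{for every }\sigma\in\cals.
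\]
Choose a member $\sigma_\Box$ of each box, and let $u_\Box=Q_{\sigma_\Box}f_\Box$. By (\ref{Q2}),
\begin{equation}\label{boxes}
\Big\|\max_\sigma\Big|Q_\sigma f-\sum_{\Box\ni\sigma}u_\Box\Big|\Big\|_4\leq Ce^\ell L_0e^{-10\ell}\leq e^{-8\ell}.
\end{equation}
If $\mathcal B$ is any family of boxes with $\|f_\Box\|_2\leq t$, then (i) and (\ref{Q1}) give
\begin{equation}\label{smallboxes}
\Big\|\max_\sigma\sum_{\Box\in\mathcal B,\ \Box\ni\sigma}|u_\Box|\Big\|_4
\leq L_0\Big(\sum_{\Box\in\mathcal B}\|u_\Box\|_4^4\Big)^{1/4}\leq CL_0^{5/4}t^{1/2}.
\end{equation}
Taking $t=C$ proves (a).

For (b), take $t=L^{-20}$. At most $CL_0L^{40}$ boxes have $\|f_\Box\|_2>t$. Their endpoints cut the range of each coordinate into at most $L^{41}$ intervals, and so divide $\cals$ into at most $L^{41P}$ classes. Two members of one class belong to exactly the same boxes with $\|f_\Box\|_2>t$. These terms cancel in the difference, and (b) follows from (\ref{boxes}) and (\ref{smallboxes}).\qed

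\section{Connected correlations}\label{sec-corr}
\subsection{Cumulants}

Fix $r,r'\in[1,2]$ and $j\geq0$. A \emph{letter} is a triple $\iota=(i,\epsilon,\tau)$ with $0\leq i\leq j$, $\epsilon=\pm1$ and $\tau\in\{1,2\}$. Its frequency is
\[
\theta_\iota=\epsilon b^i/r\ \text{ if }\tau=1,\qquad\theta_\iota=-\epsilon b^i/r'\ \text{ if }\tau=2.
\]
For a set $A$ of letters, put
\[
\theta_A=\sum_{\iota\in A}\theta_\iota,\qquad m(A)=\int e(\theta_Az)\omega(z)\,dz.
\]
Thus $m(A)=0$ if $|\theta_A|\geq\frac15$. For nonempty $A$, the cumulant $\kappa(A)$ is the coefficient of $x^A=\prod_{\iota\in A}x_\iota$ in the power series $\log\sum_{A'}m(A')x^{A'}$. We recall the standard identities
\begin{gather}
\kappa(A)=\sum_\pi(-1)^{|\pi|-1}(|\pi|-1)!\prod_{A'\in\pi}m(A'),\notag\\
m(A)=\sum_{\iota_0\in A'\subset A}\kappa(A')\,m(A\setminus A')\qquad(\iota_0\in A),\label{moment}
\end{gather}
where $\pi$ runs over the partitions of $A$. The first of these shows that
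\begin{equation}\label{crude}
|\kappa(A)|\leq|A|^{2|A|},\qquad\kappa(A)=0\ \text{ if }|\theta_A|>|A|/5.
\end{equation}

The main result of this section is uniform in $r$, $r'$ and $j$.

\begin{proposition}\label{cumulant}
There is an absolute constant $\alpha>0$ such that, for every letter $\iota_0$,
\[
\sum_{A\ni\iota_0}\alpha^{|A|}|\kappa(A)|\leq2.
\]
\end{proposition}

We use the following form of the Koteck\'y--Preiss theorem \cite{KP}; see \cite[Theorem 5.4]{FV}.

\begin{lemma}\label{KP}
Consider a finite set of objects $\gamma$, with sizes $|\gamma|>0$, weights $v_\gamma\geq0$, and a symmetric incompatibility relation $\not\sim$ such that $\gamma\not\sim\gamma$. Suppose that $\sum_{\gamma'\not\sim\gamma}v_{\gamma'}e^{|\gamma'|}\leq|\gamma|$ for all $\gamma$. Let $\Xi=\sum\prod X_\gamma$, the sum being over all pairwise compatible families. Then the power series $\log\Xi=\sum_{\mathbf n}\varphi(\mathbf n)X^{\mathbf n}$ satisfies
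\[
\sum_{\mathbf n}n_\gamma|\varphi(\mathbf n)|v^{\mathbf n}\leq v_\gamma e^{|\gamma|}\quad\text{for every }\gamma.
\]
\end{lemma}

\subsection{Proof of Proposition \ref{cumulant}}

\textbf{Step 1: polymers.} The \emph{level} of a set $A$ of letters with $\theta_A\neq0$ is $\lfloor\log_b|\theta_A|\rfloor$. Call two disjoint sets \emph{mergeable} if both have levels and these differ by at most 1. Fix a total order on all pairs of sets of letters.

The \emph{run} on a set $A$ is the following procedure. Start with the partition of $A$ into singletons. As long as two blocks are mergeable, merge the first such pair in the fixed order. A \emph{polymer} is a set whose run ends with a single block. Two polymers are \emph{compatible} if they are disjoint and the run on their union ends with these two sets as its blocks.

We claim that the final partition gives a bijection between sets of letters and pairwise compatible families of polymers. Let $A'\subset A$, and suppose that up to some moment the run on $A$ has not merged a block inside $A'$ with one outside it. Then its steps inside $A'$ form an initial segment of the run on $A'$, since each was the first available pair.

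Taking $A'$ to be one final block or the union of two, we see that the final blocks are pairwise compatible polymers. Conversely, let $A$ be a union of pairwise compatible polymers. The first step that joins two of them would also be a step of the run on the union of those two, contradicting compatibility. So there is no such step, and the run on $A$ ends with the given polymers. This proves the claim.

\medskip\noindent
\textbf{Step 2: counting.} The run on a polymer is recorded by a binary tree, whose leaves are letters and in which any two siblings are mergeable. Allow all $i\in\mathbb Z$, and let $N_m$ count such trees with $m$ leaves up to a common shift of the indices $i$. A shift by one raises every level by one. Given the two subtrees at the root up to shifts, there are therefore at most three possibilities for their relative position. Hence
\[
N_1=4,\qquad N_m\leq3\sum_{0<m'<m}N_{m'}N_{m-m'},
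\]
and comparison with the Catalan numbers gives $N_m\leq48^m$.

Let $\mathcal H(\gamma)$ be the set of levels of the blocks appearing in the run on $\gamma$. It has fewer than $2|\gamma|$ elements. Prescribing the level of one vertex of a tree fixes the shift. So for every integer $\lambda$,
\begin{equation}\label{count}
\sum_{\gamma:\ \lambda\in\mathcal H(\gamma)}(e\alpha)^{|\gamma|}\leq\varepsilon:=\sum_{m\geq1}2m(48e\alpha)^m.
\end{equation}
If $\gamma$ and $\gamma'$ are incompatible, then $\mathcal H(\gamma)$ and $\mathcal H(\gamma')$ are at distance at most 1. Thus the hypothesis of Lemma \ref{KP} holds with $v_\gamma=\alpha^{|\gamma|}$ as soon as $\varepsilon\leq1/6$.

\medskip\noindent
\textbf{Step 3: the logarithm.} The levels of distinct final blocks differ by at least 2. If the largest level is $\lambda\geq0$, then
\[
|\theta_A|\geq b^\lambda-b^{\lambda-1}-b^{\lambda-3}-\cdots>\tfrac15,
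\]
and $m(A)=0$. We may therefore keep only the polymers with $|\theta_\gamma|<1$. Let $\Xi(z)$ be their partition function as in Lemma \ref{KP}, with $X_\gamma=x^\gamma e(\theta_\gamma z)$. By Step 1,
\[
\sum_Am(A)x^A=\int\Xi(z)\omega(z)\,dz.
\]

We work in the Banach algebra of power series in the $x_\iota$, with norm $\|\sum c_{\mathbf m}x^{\mathbf m}\|=\sum|c_{\mathbf m}|\alpha^{|\mathbf m|}$. Let $\Psi(z)=\log\Xi(z)$. By Lemma \ref{KP} and (\ref{count}),
\begin{align*}
\|\Psi(z)-\Psi(0)\|&\leq\sum_\gamma(e\alpha)^{|\gamma|}|e(\theta_\gamma z)-1|\\
&\leq\varepsilon\sum_{\lambda<0}\min(2,2\pi b^{\lambda+1}|z|)\leq C\varepsilon\log(2+|z|),
\end{align*}
with $C$ absolute. For small $\alpha$ it follows that $\|\int e^{\Psi(z)-\Psi(0)}\omega(z)\,dz-1\|\leq\frac12$. Consequently $\log\int\Xi\omega$ differs from $\Psi(0)$ by an element of norm at most 1. The terms of $\Psi(0)$ that involve $x_{\iota_0}$ have norm at most $\sum_{\gamma\ni\iota_0}(e\alpha)^{|\gamma|}\leq\varepsilon$. This proves the proposition.\qed

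\medskip
We now require in addition that $s_0\leq e^{-4}\alpha$.

\section{The estimates for $\calm$ and $\mathfrak M$}\label{sec-est}

In this section we prove Proposition \ref{recursion}. Let $\calv$ be a family as in the definition of $B(\ell)$, and let $F\geq0$ with $\|F\|_*=1$. Partition $[0,1]$ into sets $E_\sigma$ so that $\max_\tau T_\tau F=T_\sigma F$ on $E_\sigma$. Let $J$ be the largest value of $n$ occurring in $\calv$, and put
\[
\delta=(2\lceil L^8\rceil)^{-1}.
\]

\subsection{Selection of the stars}

For $0\leq j<J$ and $k\in\{\frac12,1,\frac32,\dots\}$, let $\calv_{j,k}$ be the set of $(r,n)\in\calv$ such that $n>j$ and
\begin{equation}\label{bin}
k\leq\eta/r<k+\tfrac12\quad\text{for some }\eta\in\Lambda_j\text{ with }w(\eta)\leq W.
\end{equation}
The word $\eta$ is determined by $r$ and $k$.

Go through $j=J-1,\dots,0$, and for each $j$ through all $k$. If the members of $\calv_{j,k}$ that are not yet assigned satisfy $\sum|E_\sigma|\geq\delta$, assign them all to $(j,k)$ and give them the \emph{cut} $n'=j+1$. Pairs that are never assigned get the cut $n'=0$. At most $\delta^{-1}$ groups are formed.

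For $\sigma=(r,n)$, write $\sigma'=(r,n')$. Let
\[
\calu_j=\{\sigma\in\calv:n'\leq j<n\},\qquad\calu_{j,k}=\calu_j\cap\calv_{j,k}.
\]
The members of $\calu_j$ were still unassigned after stage $j$, so that
\begin{equation}\label{rare}
\sum_{\sigma\in\calu_{j,k}}|E_\sigma|<\delta\quad\text{for all }j,k.
\end{equation}
We split
\begin{equation}\label{split}
\int_0^1\max_\sigma T_\sigma F=\sum_\sigma\int_{E_\sigma}T_{\sigma'}F+\int FH,\qquad
H=\sum_\sigma(T_\sigma^*-T_{\sigma'}^*)\one_{E_\sigma}.
\end{equation}

\subsection{The frequencies below the cut}

\begin{lemma}\label{coarse}
We have $\sum_\sigma\int_{E_\sigma}T_{\sigma'}F\leq B(\ell/2)+CL^{-3}$.
\end{lemma}

\begin{proof}
Suppose that $\sigma$ is assigned to $(j,k)$, with word $\eta$. Round $\eta/r$ down to a multiple $\tilde k$ of $\delta$, and put $\tilde r=\eta/\tilde k$ and $\tilde\sigma=(\tilde r,j+1)$. Then $1\leq\tilde r\leq3$ and $|1/r-1/\tilde r|\leq2\delta b^{-j}$. By (\ref{harnack}),
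\[
|T_{\sigma'}F-T_{\tilde\sigma}F|\leq C\delta\,T_{\tilde\sigma}(\jb zF).
\]
The pairs $\tilde\sigma$ form at most $\delta^{-2}$ stars, indexed by $j$ and $\tilde k$. Divide each star into classes by Proposition \ref{star}(b), and for each class choose one $\tau\in\calv$ such that $\tilde\tau$ lies in it.

Let $\tau(\sigma)$ be the representative of the class of $\tilde\sigma$. We bound the maximum over the stars by the $\ell^4$ sum, and use both parts of Proposition \ref{star}. This gives
\[
\Big\|\max_\sigma|T_{\sigma'}F-T_{\tau(\sigma)'}F|\Big\|_{L^4[0,1]}\leq C\delta^{-1/2}(\delta L+L^{-8})\leq CL^{-3},
\]
where the maximum is over the assigned pairs. For unassigned pairs, $T_{\sigma'}=T_{(1,0)}$. The pairs $\tau(\sigma)'$, together with $(1,0)$, number at most
\[
\delta^{-2}\exp((\log\ell)^8)+1\leq e^{\ell/2},
\]
and the lemma follows.
\end{proof}

\subsection{The frequencies above the cut}

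Since $R^a_{j+1}(y)-R^a_j(y)=a\cos(2\pi b^jy)R_j^a(y)$, we have $H=\sum_j(H_j+\overline{H_j})$, where
\[
H_j(z)=\sum_{\sigma\in\calu_j}\int_{E_\sigma}\sum_{\zeta\in\Lambda_j}(a/2)^{w(\zeta)}e\Big(\zeta\,\frac{z-x}r\Big)dx.
\]
The frequencies of $H_j$ lie in $(\frac35b^j,\frac43b^j)$. These intervals and their reflections are more than 1 apart, so that
\[
\|H\|_\omega^2=2\sum_j\|H_j\|_\omega^2.
\]
For $\sigma=(r,n)$ and $\eta\in\Lambda_j$, put
\[
h_{\sigma,\eta}(z)=\int_{E_\sigma}\nu^a_{\eta,j+1}\Big(\frac{z-x}r\Big)dx.
\]
Given two members $\sigma,\tau$ of $\calv$, with dilations $r,r'$, a pair of words $(\eta,\eta')$ determines a set $A(\eta,\eta')$ of letters. Its total frequency is $\eta/r-\eta'/r'$. Write $\kappa_{\sigma,\tau}(\eta,\eta')$ for its cumulant.

\begin{lemma}\label{expand}
We have
\[
\|H_j\|_\omega^2\leq\sum_{\sigma,\tau\in\calu_j}\ \sum_{\eta,\eta'\in\Lambda_j}(a/2)^{w(\eta)+w(\eta')}|\kappa_{\sigma,\tau}(\eta,\eta')|\int|h_{\sigma,\eta}||h_{\tau,\eta'}|\,\omega.
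\]
\end{lemma}

\begin{proof}
On expanding the square, a pair $x\in E_\sigma$, $x'\in E_\tau$ contributes
\[
\sum_{\zeta,\zeta'\in\Lambda_j}(a/2)^{w(\zeta)+w(\zeta')}e\Big(-\frac{\zeta x}r+\frac{\zeta'x'}{r'}\Big)m(A(\zeta,\zeta')).
\]
Apply (\ref{moment}), with $\iota_0$ the leading letter of $\zeta$. The subset $A'$ equals $A(\eta,\eta')$, where $\eta\in\Lambda_j$ consists of some of the terms of $\zeta$, and $\eta'$ of some of the terms of $\zeta'$. If $\eta'$ omits the leading term of $\zeta'$, then (\ref{size}) gives
\[
|\theta_{A\setminus A'}|\geq(\tfrac35-\tfrac13)b^j>\tfrac15,
\]
and the term vanishes. So we may assume that $\eta'\in\Lambda_j$.

Fix $\eta$ and $\eta'$, and sum over the remaining digits of $\zeta$ and $\zeta'$. This restores the factors of the two Riesz products at the positions outside $\supp\eta$ and $\supp\eta'$. After integration in $x$ and $x'$, we obtain $(a/2)^{w(\eta)+w(\eta')}\kappa_{\sigma,\tau}(\eta,\eta')$ times
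\[
\int e\Big(-\frac{\eta z}r+\frac{\eta'z}{r'}\Big)h_{\sigma,\eta}(z)\overline{h_{\tau,\eta'}(z)}\,\omega(z)\,dz.
\]
Taking absolute values proves the lemma.
\end{proof}

Sum the bound in Lemma \ref{expand} over $j$. Let $\Xi_{\rm long}$ denote the part with $w(\eta)+w(\eta')>W$, and $\Xi_{\rm short}$ the rest. Let $p_\sigma$ and $d_{\sigma,\eta}$ be the functions of Lemma \ref{level}, with $E=E_\sigma$ and with the dilation $r$ of $\sigma$. They are periodic with period $r$. We also write
\[
(R*_ru)(z)=\int_0^1R(y)u(z-ry)\,dy.
\]
The two factorizations in (\ref{factor}), together with (\ref{dominate}), give for $\eta\in\Lambda_j$
\begin{align}
(a/2)^{w(\eta)}|h_{\sigma,\eta}|&\leq s^{w(\eta)}\,R_j^s*_r|d_{\sigma,b^j}|,\label{hlong}\\
|h_{\sigma,\eta}|&\leq2^{w(\eta)}\,R_j^s*_r|d_{\sigma,\eta}|.\label{hshort}
\end{align}

\subsection{Long words}

\begin{lemma}\label{long}
We have $\Xi_{\rm long}\leq C\ell^{-3}(B(\ell)+1)^2$.
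\end{lemma}

\begin{proof}
By (\ref{hlong}) and Proposition \ref{cumulant},
\[
\Xi_{\rm long}\leq2(s/\alpha)^W\sum_j\Big\|\sum_{\sigma\in\calv}R_j^s*_r|d_{\sigma,b^j}|\Big\|_\omega^2,
\]
and $(s/\alpha)^W\leq\ell^{-4}$.

Choose a Schwartz function $\Phi$ with $\widehat\Phi=1$ on $[-\frac13,\frac13]$ and $\widehat\Phi=0$ outside $[-\frac35,\frac35]$, and let $\Phi_j=b^j\Phi(b^j\cdot)$. For any bounded $r$-periodic function $u$, (\ref{size}) gives
\[
R_j^s*_ru=\Phi_j*(R_J^s*_ru).
\]
The kernel $\Phi_j$ does not depend on $r$, and convolution with it is bounded on $L^2(\omega)$ uniformly in $j$. We may therefore replace $R_j^s$ by $R_J^s$ above, at the cost of a constant. By Minkowski's inequality and Lemma \ref{level} with $m=1$,
\begin{align*}
\Xi_{\rm long}&\leq C\ell^{-4}\Big\|\sum_\sigma R_J^s*_r\Big(\sum_j|d_{\sigma,b^j}|^2\Big)^{1/2}\Big\|_\omega^2\\
&\leq C\ell^{-3}\Big\|\sum_\sigma R_J^s*_r(p_\sigma+e^{-2\ell})\Big\|_\omega^2.
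\end{align*}
Finally, $R_J^s*_rp_\sigma=T^*_{(r,J)}\one_{E_\sigma}$ by (\ref{factor}), so (\ref{dual}) applies.
\end{proof}

\subsection{Short words}

\begin{lemma}\label{short}
We have $\Xi_{\rm short}\leq CL^{-1}$.
\end{lemma}

\begin{proof}
For $\sigma\in\calu_{j,k}$, let $\eta=\eta(\sigma,j,k)$ be the word in (\ref{bin}). Put
\[
G_{j,k}=\sum_{\sigma\in\calu_{j,k}}|h_{\sigma,\eta}|.
\]
By (\ref{crude}), the cumulants in $\Xi_{\rm short}$ are at most $W^{2W}$, and they vanish unless $|\eta/r-\eta'/r'|\leq W/5$. Hence
\[
\Xi_{\rm short}\leq W^{2W}\sum_j\sum_{|k-k'|\leq W}\int G_{j,k}G_{j,k'}\,\omega\leq L\sum_{j,k}\|G_{j,k}\|_\omega^2.
\]
As $\omega\asymp\jb z^{-8}$, it suffices to prove that for every integer $m$,
\begin{equation}\label{window}
\sum_{j,k}\|G_{j,k}\|_{L^2[m,m+1]}^2\leq C\jb m^3L^{-2}.
\end{equation}

Let $f_{j,k}\geq0$ be supported in $[m,m+1]$, with $\sum\|f_{j,k}\|_2^2=1$. Define
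\begin{align*}
U_{j,k}(z)&=\max_{\sigma\in\calu_{j,k}}\int_0^1f_{j,k}(z+ry)R_j^s(y)\,dy,\\
V_{j,k}(z)&=\max_{\sigma\in\calu_{j,k}}\int_{|z'-z|\leq4}f_{j,k}(z')R_j^s\Big(\frac{z'-z}{\eta/k}\Big)dz'.\end{align*}
Both functions are supported in $I=[m-4,m+5]$. The pairs $(\eta/k,j)$ with $\sigma\in\calu_{j,k}$ form a star, and $|1/r-k/\eta|\leq b^{-j}$. By (\ref{harnack}), and by Proposition \ref{star}(a) applied after translation to each unit interval in $I$,
\begin{equation}\label{UV}
\sup_{|t|\leq2b^{-j}}U_{j,k}(z+t)\leq CV_{j,k}(z),\qquad\|V_{j,k}\|_4\leq CL\|f_{j,k}\|_2.
\end{equation}

Write $\tilde p_\sigma=p_\sigma+e^{-2\ell}$. By (\ref{hshort}) and the Cauchy--Schwarz inequality,
\[
\sum_{j,k}\int f_{j,k}G_{j,k}\leq2^W\sum_{j,k}\sum_{\sigma\in\calu_{j,k}}\int|d_{\sigma,\eta}|\,U_{j,k}\leq2^W(X_1X_2)^{1/2},
\]
where
\[
X_1=\sum_\sigma\int_I\frac1{\tilde p_\sigma}\sum_{w(\eta)\leq W}|d_{\sigma,\eta}|^2,\qquad
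X_2=\sum_{j,k}\sum_{\sigma\in\calu_{j,k}}\int\tilde p_\sigma U_{j,k}^2.
\]
Here we used that, for fixed $\sigma$, distinct pairs $(j,k)$ give distinct words. Since $\int_Ip_\sigma\leq C|E_\sigma|$, Lemma \ref{level} gives $X_1\leq(C\ell)^W$.

It remains to bound $X_2$. By (\ref{UV}), the terms $e^{-2\ell}$ contribute at most $Ce^{-\ell}L^2$. For the other terms, note that $R_J^s(y)=R_j^s(y)R_{J-j}^s(b^jy)$, and that the last factor has mean 1 on every interval of length $b^{-j}$. Divide the line into intervals of length $rb^{-j}$, and use (\ref{harnack}) and (\ref{UV}) on each of them. For $x\in[0,1]$, this gives
\begin{align*}
\int U_{j,k}^2(z)R_J^s\Big(\frac{z-x}r\Big)dz
&\leq C\int V_{j,k}^2(z)R_j^s\Big(\frac{z-x}r\Big)dz\\
&\leq C\jb m\,T^s_{(\eta/k,j)}(V_{j,k}^2)(x).
\end{align*}
Integrate over $x\in E_\sigma$ and sum over $\sigma\in\calu_{j,k}$. By (\ref{rare}), H\"older's inequality and a second application of Proposition \ref{star}(a),
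\begin{align*}
\sum_{\sigma\in\calu_{j,k}}\int p_\sigma U_{j,k}^2
&\leq C\jb m\,\delta^{3/4}L\,\big\|\jb z^2V_{j,k}^2\big\|_2\\
&\leq C\jb m^3\delta^{3/4}L^3\|f_{j,k}\|_2^2.
\end{align*}
Thus $X_2\leq C\jb m^3L^{-3}$. Since $4^WX_1\leq L$, the estimate (\ref{window}) follows by duality.
\end{proof}

\begin{proof}[Conclusion of the proof of Proposition \ref{recursion}]
Lemmas \ref{expand}--\ref{short} give
\[
\|H\|_\omega\leq C\ell^{-3/2}(B(\ell)+1).
\]
Insert this bound and Lemma \ref{coarse} in (\ref{split}), using $|\int FH|\leq\|H\|_\omega$. Taking the supremum over $F$ and $\calv$ proves the proposition, and with it Theorem \ref{main}.
\end{proof}

\section{Differentiation results}
\subsection{Proof of Theorem \ref{cons}}

For $m\in\mathbb Z$, let $\mathfrak M_m$ be the maximal operator with $2^{-m}\leq r\leq2^{1-m}$. By scaling, it has the same $L^p$ norm as $\mathfrak M$. If $|E|=0$, then $\mathfrak M_m\one_E=0$ a.e.\ for every $m$. This is (a).

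For (b), let $f_m(x)$ be the mean of $f$ over $[x,x+2^{-m}]$. The Dini condition and Theorem \ref{main} give
\[
\sum_{m\geq0}\|\mathfrak M_m(f-f_m)\|_p^p<\infty.
\]
Hence $\mathfrak M_m(f-f_m)\to0$ a.e. At every Lebesgue point $x$ of $f$, we also have $f_m(x+h)\to f(x)$ uniformly in $|h|\leq2^{2-m}$. The conclusion follows.\qed

\subsection{Moving the centre}

We prove Proposition \ref{shift}. Given $d\geq1$, choose $n$ so that $\{b^tc:0\leq t<n\}$ is $b^{-d}/10$-dense modulo 1. Let
\[
f(z)=\sum_{0\leq l<d}e(b^{n+l}z)\quad\text{for }|z|\leq5+2|c|,
\]
and let $f=0$ elsewhere. The frequencies are lacunary, so $\|f\|_p\leq C_{p,c}\sqrt d$.

For $x\in[0,1]$, choose $0\leq t<n$ so that $\beta=b^n(x+c)+b^tc$ is within $b^{-d}/10$ of an integer. Put $r=1+b^{t-n}$. Each $rb^{n+l}=b^{n+l}+b^{t+l}$ is a word of weight 2, and therefore
\[
\Big|\int f(x+r(y+c))\,d\mu(y)\Big|=\frac{a^2}4\Big|\sum_{0\leq l<d}e(b^l\beta)\Big|\geq\frac{a^2d}8.
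\]
The maximal function is thus at least $a^2d/8$ on $[0,1]$. Letting $d\to\infty$ completes the proof.\qed

\end{document}
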